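\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\G}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CLE}{CLE}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{Double dimers, free fields and the universality of $\CLE_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The loops formed by two independent dimer configurations are expected to converge to the Conformal Loop Ensemble $\CLE_4$ whenever the dimer height function converges to the Gaussian free field. Existing convergence results rest on exact computations for particular graphs and boundary conditions.

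We prove this implication for arbitrary weighted planar bipartite graphs. If the height fluctuations converge to the Dirichlet free field, and their covariance converges locally in $L^2$, then the regions enclosed by the double-dimer loops converge to those of the nested $\CLE_4$, jointly with the fields. This applies in particular to lozenge tilings of the hexagon. The proof uses neither the Kasteleyn operator nor crossing estimates.
\end{abstract}

\section{Introduction}

A dimer configuration on a weighted graph is a perfect matching, drawn with probability proportional to the product of its edge weights. If the graph is planar and bipartite, the matching is encoded by a height function on the faces. For dominoes in Temperleyan domains, Kenyon \cite{Ken_conf,Ken_GFF} showed that the height fluctuations converge to the Gaussian free field. The same limit is expected in any simply-connected liquid region, in the conformal structure determined by the limit shape \cite{KO}. This is now known in many situations, by a variety of methods; see for instance \cite{Ken_honey,Pet,Rus,BLR,Huang}.

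The union of two independent configurations is a family of disjoint loops, the {\em double-dimer} loops. They are the level lines of the difference of the two height functions. The level loops of the free field form a nested Conformal Loop Ensemble $\CLE_4$ \cite{SchShe,SheWer,ASW}, and Kenyon conjectured that this is the scaling limit of double dimers.

Progress on this conjecture has not come from the free field. Kenyon \cite{Ken_DD} expressed $\SL_2$ topological correlators of the loops as twisted Kasteleyn determinants and proved their conformal invariance. For the square lattice in the half-plane, Dub\'edat \cite{Dub} identified their limits with isomonodromic $\tau$-functions, and these with $\CLE_4$ correlators. Basok and Chelkak \cite{BC}, together with an estimate of Bai and Wan \cite{BW}, deduced the convergence of the homotopy types of the loops relative to finitely many punctures; the nesting field is treated in \cite{BI}. Convergence as curves was recently obtained in the half-plane \cite{OAI}, and then by Li \cite{Li} in the Aztec diamond. These results depend on a detailed analysis of the Kasteleyn operator or of the transfer matrix of the graph at hand.

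The reason for this detour is explained in \cite{Dub}. To pass from a height function to its level lines, one normally explores some of the lines and applies the convergence theorem again in what remains, as in \cite{DLQ,ADHLM} for other models. For dimers, what remains is a domain with a rough random boundary. The model is very sensitive to its boundary, and no convergence theorem is available there.

Our goal is to show that convergence to the free field in the original domain is nevertheless enough, whatever the graph. Let $D$ be a bounded simply-connected domain. Let $g=g_D$ be its Dirichlet Green function, normalized as usual for dimers by $g(x,y)\sim-\frac1{2\pi^2}\log|x-y|$. Let $(\Gamma_n)$ be any sequence of finite, weighted, bipartite plane graphs which admit perfect matchings, and let $\iota_n$ be any measurable map from $D$ to the faces of $\Gamma_n$. Typically $\iota_n(x)$ is the face containing $\Psi(x)$, where $\Psi$ uniformizes the liquid region. Through $\iota_n$, the centered height function (with unit steps) becomes a random function $h^n$ on $D$. We assume:
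\begin{enumerate}
\item[(H1)] for each $f\in C_c^\infty(D)$, $\int fh^n$ converges in law to a centered Gaussian of variance $\iint f(x)g(x,y)f(y)$;
\item[(H2)] the covariance $C_n(x,y)=\E(h^n(x)h^n(y))$ converges to $g$ in $L^2_{\rm loc}(D\times D)$.
\end{enumerate}
A double-dimer loop $\ell$ has a {\em region} $O_\ell=\{x\in D:\ell\text{ surrounds }\iota_n(x)\}$, a {\em sign} $\eps_\ell=\pm1$ given by its orientation, and a {\em generation} (outermost loops have generation one). We say that two families of regions are within $\eta$ if there is a partial pairing between them, leaving out only regions of area at most $\eta$, such that paired regions have the same sign, the same generation, and a symmetric difference of area at most $\eta$.

\begin{Thm}\label{Thm:main}
Assume {\rm(H1)} and {\rm(H2)}. Let $h_1^n,h_2^n$ be the centered height functions of two independent dimer configurations on $\Gamma_n$. Then
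$$\big(h_1^n,h_2^n,(O_\ell,\eps_\ell)_\ell\big)$$
converges in law. In the limit, $h_1$ and $h_2$ are independent free fields with covariance $g$, and the signed regions are the labelled interiors of the nested $\CLE_4$ formed by the level loops of $h_1-h_2$.
\end{Thm}
Fields converge in the sense of their pairings with test functions. The level loops are defined in Section \ref{Sec:GFF}.
\begin{proof}
Combine Lemma \ref{Lem:compact} with Theorem \ref{Thm:nested}.
\end{proof}

We record three consequences. The first concerns the polygons studied by Petrov \cite{Pet}, which include all hexagons and may have arbitrarily many sides.

\begin{Cor}\label{Cor:hex}
Consider two independent uniform lozenge tilings of a polygon in the class of \cite{Pet}, with mesh $1/N$. Let $\Psi$ map the unit disk $\U$ onto the liquid region, conformally for the complex structure of the limit shape. As $N\to\infty$, the parts of the liquid region enclosed by the double-dimer loops converge in law to the images under $\Psi$ of the loop interiors of a nested $\CLE_4$ in $\U$.
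\end{Cor}
\begin{proof}
Since $\Psi$ is a diffeomorphism, (H1) is Theorem 1.3 of \cite{Pet}. Its proof (Section 5.4 there) provides two locally uniform estimates. For some $c>0$, the convergence $C_N-g\to0$ of Theorem 1.2 there holds down to mutual distance $N^{-c}$; and $C_N=O(N^\eta)$ for every $\eta>0$, including on the diagonal. Pairs of points at distance less than $N^{-c}$ contribute $O(N^{2\eta-2c})$ to $\iint C_N^2$, so (H2) holds.
\end{proof}

\begin{Cor}
Assume {\rm(H1)} and {\rm(H2)}, and let $N^n(x_1,\dots,x_p)$ be the number of loops surrounding all of $\iota_n(x_1),\dots,\iota_n(x_p)$. Jointly for all $p\geq2$, these functions converge in law in $L^1_{\rm loc}(D^p)$ to their counterparts for the nested $\CLE_4$.
\end{Cor}
\begin{proof}
Theorem \ref{Thm:main} deals with the large regions, and \eqref{eq:small} with the small ones.
\end{proof}

\begin{Cor}
Assume {\rm(H1)} and {\rm(H2)}, with $D$ a Jordan domain, $\Gamma_n$ drawn in $\overline D$, and $\iota_n(x)$ the face containing $x$. If the loop ensembles are tight in the space of locally finite ensembles of simple loops (Section 2.3 of \cite{Dub}), they converge in that space to the nested $\CLE_4$.
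\end{Cor}
\begin{proof}
Take a joint subsequential limit of curves and regions. A limiting simple loop $\gamma$ has nonempty interior, so the corresponding regions converge to the interior $O$ of a $\CLE_4$ loop. Up to null sets, $O$ contains the interior of $\gamma$ and misses its exterior. The two Jordan domains thus have the same closure, and $\gamma=\partial O$. Conversely, every $\CLE_4$ region comes from loops with diameter bounded below.
\end{proof}

Some comments on the scope of Theorem \ref{Thm:main}:
\begin{enumerate}
\item Nothing is assumed on degrees, weights, periodicity or boundary conditions. Condition (H2) holds for instance if $C_n\to g$ almost everywhere, with a locally uniform logarithmic bound. We do not know whether it can be dropped.
\item The hypotheses do not refer to the drawing of $\Gamma_n$, so they cannot rule out long thin excursions of the loops. We do not prove tightness as curves. In this respect \cite{OAI,Li} say more for the two geometries they treat.
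\end{enumerate}

The starting point of the proof is that the two configurations are independent both before and after the outermost loops have been revealed. (This is the rectangle property of two-party protocols in communication complexity.) The exploration therefore says no more about each height function than it says about their difference. We force the two fields to agree on an annulus, by conditioning on Gaussian observations as in stochastic localization \cite{Eld}. A cluster swap, in the sense of Sheffield \cite{She_RS}, shows that the difference is then screened. It follows that each field has the Markov property of the free field away from the explored loops, and that these loops occupy a thin set. To show that the boundary conditions on them are Dirichlet, we use a second moment argument modelled on Garban's four-arm bound \cite{SchSmi}, and an elementary form of Makarov's theorem \cite{Mak}. The loops are then identified by the uniqueness theorem of Aru, Sep\'ulveda and Werner \cite{ASW}.

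Section 2 recalls the discrete and continuous objects and lists the few facts on dimers that we need. Section 3 constructs subsequential limits. Section 4 identifies them with $\CLE_4$. Three auxiliary lemmas are proved in Section 5.

\section{Background and notations}

\subsection{Dimers and double dimers}

Let $\Gamma$ be a finite bipartite plane graph, not necessarily connected, with positive edge weights and at least one perfect matching. Given two matchings ${\mf m}_1,{\mf m}_2$, direct the edges of ${\mf m}_1$ from white to black and those of ${\mf m}_2$ from black to white. Once doubled edges are discarded, this leaves disjoint directed cycles, the {\em loops}. Set $\eps_\ell=1$ if $\ell$ is counterclockwise and $\eps_\ell=-1$ otherwise. Loops which are not outermost are called {\em inner}.

The centered height function $h=h({\mf m})$ is characterized by $\E h=0$ and
$$h({\mf m}_1)-h({\mf m}_2)=\sum_\ell\eps_\ell\ind_{O_\ell}.$$
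Here and below, functions on faces are pulled back to $D$ by a measurable map $\iota$. For independent samples ${\mf m}_1,{\mf m}_2$ we write
$$h_i=h({\mf m}_i),\qquad\phi=h_1-h_2,\qquad\sigma=h_1+h_2,\qquad u=\sum_{\ell\text{ outermost}}\eps_\ell\ind_{O_\ell}.$$
Let $V^\circ$ be the set of vertices lying strictly inside some loop. Let $\G$ be the $\sigma$-algebra generated by $V^\circ$ and by the restrictions of ${\mf m}_1,{\mf m}_2$ to the other vertices. It determines the outermost loops and their signs. Let $C$ be the covariance kernel of $h_2$ and $\hat C$ its conditional covariance kernel given $\G$. For operators, $\|\cdot\|$ is the Hilbert--Schmidt norm.

\begin{Lem}\label{Lem:discr}
\begin{enumerate}
\item Given the unoriented superposition, the signs are independent and uniform. The superposition determines $\sigma$.
\item Given $\G$, the restrictions of ${\mf m}_1$ and ${\mf m}_2$ to the interiors of the outermost loops are independent dimer configurations. In particular, $h_1-u$ and $h_2$ are conditionally independent and identically distributed.
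\item For $x\in D$, we have $\E\big(\phi(x)+1\,\big|\,\G,\sigma,|\phi+1|\big)\geq0$.
\item Let $\nu$ be a finite measure on $D$ and $T$ an orthogonal projection of $L^2(\nu)$. Then
\begin{equation}\label{eq:walsh}
\E\sum_{\ell\neq\ell'}\langle\ind_{O_\ell},T\ind_{O_{\ell'}}\rangle^2\leq8\|TCT\|^2,\qquad\E\|T\hat CT\|^2\leq\|TCT\|^2.
\end{equation}
\end{enumerate}
\end{Lem}
\begin{proof}
\begin{enumerate}
\item Exchanging the two matchings along a loop reverses its sign, and preserves both $\sigma$ and the product of the weights.
\item By planarity, the vertices inside an outermost loop are matched among themselves. Any other pair of matchings of these vertices produces the same outermost loops. This gives the first claim. The function $h_1-u$ is the height function of the matching which equals ${\mf m}_1$ on $V^\circ$ and ${\mf m}_2$ elsewhere.
\item Consider the loops $\ell$ such that the signs of $\ell$ and of the loops surrounding it sum to $-1$, and which are outermost with this property. Reverse all loops strictly inside them. This is a measure-preserving involution. It fixes $\sigma$ and the data generating $\G$. It changes $\phi+1$ into its opposite inside the selected loops. Elsewhere $\phi+1$ is unchanged and positive.
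\item Let $X=\langle h_1,Th_2\rangle$, so that $\E X^2=\|TCT\|^2$. We have $4X=\langle\sigma,T\sigma\rangle-\langle\phi,T\phi\rangle$. By (1), the conditional variance of $X$ given the superposition is $\frac18\sum_{\ell\neq\ell'}\langle\ind_{O_\ell},T\ind_{O_{\ell'}}\rangle^2$. By (2), $\E(X^2|\G)=\Tr(TM_1TM_2)$, where the conditional second moment operators $M_i$ dominate $\hat C$. Hence $\E(X^2|\G)\geq\|T\hat CT\|^2$.
\end{enumerate}
\end{proof}

\subsection{Free field and $\CLE_4$}\label{Sec:GFF}

Set $L=-\pi\Delta$, so that for a bounded open set $U$ the Green operator $g_U$ inverts $L$ with Dirichlet conditions. We write $(f,f')=\int ff'$, and $h(f)$ for the pairing of a distribution with a test function. A free field $h$ with covariance $g$ is a centered Gaussian element of $H^{-1}(D)$. The variable $h(f)$ is defined for all $f\in L^2(D)$, and
$$\E\big(h(f)h(L\psi)\big)=(f,\psi),\qquad\psi\in C_c^\infty(D).$$
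The difference $\phi$ of two independent copies has covariance $2g$. Then $\sqrt{\pi/2}\,\phi$ has the normalization of \cite{ASW}, where the height gap is $2\lambda=\sqrt{\pi/2}$. So the height gap of $\phi$ is $1$. The following coupling is due to Miller and Sheffield; its uniqueness is contained in Proposition 1 of \cite{ASW}.

\begin{Thm}\label{Thm:ASW}
Let $\phi$ be a free field with covariance $2g_D$. There is a pair $(A,u)$, measurable with respect to $\phi$, such that:
\begin{enumerate}
\item $A$ is a relatively closed subset of $D$ with zero area, and $A\cup\partial D$ is connected;
\item $u$ is constant and equal to $\pm1$ on each component of $D\setminus A$;
\item given $(A,u)$, $\phi-u$ is a free field with covariance $2g_{D\setminus A}$.
\end{enumerate}
Any pair coupled with $\phi$ and having these properties is a.s.\ equal to $(A,u)$. The components of $D\setminus A$ are the loop interiors of a $\CLE_4$. Given $A$, their labels are independent and uniform.
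\end{Thm}
Iterating with $\phi-u$ in each component defines the labelled nested $\CLE_4$ of level loops of $\phi$.

We fix a smooth radial probability density $\theta$, compactly supported in $\U$ and bounded below on $B(0,\frac12)$, and set $\theta_r=r^{-2}\theta(\cdot/r)$. We shall use Newton's theorem: a smooth radial function with zero integral and compact support in a disk is the Laplacian of a smooth radial function with compact support in that disk. Relations between regions are understood up to null sets.

\section{Convergence}

From now on (H1) and (H2) are in force, and objects attached to $\Gamma_n$ carry an index $n$. In this section we extract subsequential limits, first of the regions and then of the exploration.

\subsection{Regions}

Choose a probability measure $\nu$ on $D$ whose density is bounded, and bounded below on compact sets. By (H2), if the density decays fast enough near $\partial D$, then $C_n\to g$ in $L^2(\nu\otimes\nu)$. Let $\Pi$ range over the conditional expectations in $L^2(\nu)$ associated with a refining sequence of finite partitions generating the Borel sets. Then
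$$\delta_\Pi=\lim_n\|(1-\Pi)C_n(1-\Pi)\|$$
tends to $0$ along this sequence.

List the loops as $\ell_1,\ell_2,\dots$ by decreasing $\nu(O_\ell)$. Ties are broken by a fixed order on the cycles of $\Gamma_n$ in which a cycle precedes those it surrounds. The list is completed by empty regions with independent signs. Write $i\succ j$ if $\ell_i$ surrounds $\ell_j$; this implies $i<j$. The words outermost, inner and generation refer to this relation, also in the limit.

\begin{Lem}\label{Lem:compact}
We have
\begin{equation}\label{eq:small}
\lim_{\eta\searrow0}\limsup_n\E\sum_{\ell:\nu(O_\ell)\leq\eta}\nu(O_\ell)^2=0.
\end{equation}
Every subsequence has a further subsequence along which the fields $h_1^n,h_2^n$, the signs, the relation $\succ$ and the functions $\ind_{O_i^n}\in L^1(D)$ converge jointly in law. In the limit:
\begin{enumerate}
\item $h_1,h_2$ are independent free fields with covariance $g$;
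\item the signs are independent and uniform given $((O_i)_i,\succ)$, and $\phi=\sum_i\eps_i\ind_{O_i}$;
\item the outermost regions partition $D$.
\end{enumerate}
\end{Lem}
\begin{proof}
By Lemma \ref{Lem:discr}, $\E\sum_\ell\nu(O_\ell)^2=2\langle1,C_n1\rangle$ is bounded. By \eqref{eq:walsh} with $T$ the identity, $\E\sum_{\ell,\ell'}\nu(O_\ell\cap O_{\ell'})^2$ is bounded as well.

Let $S$ be the set of loops with $\nu(O_\ell)\leq\eta$. Testing the operator $\sum_{\ell\in S}\Pi\ind_{O_\ell}\otimes\Pi\ind_{O_\ell}$ on the unit vector $1$ gives
$$\Big(\sum_{\ell\in S}\nu(O_\ell)^2\Big)^2\leq\sum_{\ell,\ell'\in S}\langle\ind_{O_\ell},\Pi\ind_{O_{\ell'}}\rangle^2.$$
If neither of two distinct loops surrounds the other, we may replace $\Pi$ by $1-\Pi$ in their term and use \eqref{eq:walsh}. For nested or equal loops, the inner product is at most $\eta c_\Pi^{-1}\nu(O_\ell\cap O_{\ell'})$, where $c_\Pi>0$ is the smallest mass of a cell. So the expectation of the right-hand side is asymptotically at most $8\delta_\Pi^2+O(\eta^2c_\Pi^{-2})$. This proves \eqref{eq:small}.

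Extract a subsequence along which everything converges in law, with $\ind_{O_i^n}$ converging {\em weakly} to a function $p_i:D\to[0,1]$. The number of regions of mass larger than $\eta$ is tight, so \eqref{eq:small} gives $\phi=\sum_i\eps_ip_i$. We must show that the $p_i$ are indicators; weak convergence is then strong.

For $i<j$, the limit $a_{ij}$ of $\nu(O_i^n\cap O_j^n)$ is $\int p_jd\nu$ if $i\succ j$, and $0$ otherwise. By \eqref{eq:walsh} and Fatou's lemma, $\E(a_{ij}-\langle p_i,\Pi p_j\rangle)^2\leq8\delta_\Pi^2$. Hence $a_{ij}=\langle p_i,p_j\rangle$. In both cases $p_i\in\{0,1\}$ a.e.\ on $\{p_j>0\}$. It is therefore enough to show that, for each $J$, the set
$$E=\{x:p_j(x)=0\text{ for all }j>J\}$$
has zero area.

Fix $x\in D$ and a small disk $B=B(x,r)$. Let $Q=\sum_{j>J}p_j\otimes p_j$. Apply \eqref{eq:walsh} with Lebesgue measure on $B$, and use the weak lower semicontinuity of the norm:
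$$\E\iint_{B\times B}Q^2\leq\iint_{B\times B}(8g^2+2g)=O(|B|^2\log^2r).$$
Since $Q$ vanishes unless both of its arguments are outside $E$, the conditional variance of the average $\phi(\ind_B)/|B|$ given $(p_i)_i$ is at most
$$J+\frac{|B\setminus E|}{|B|^2}\Big(\iint_{B\times B}Q^2\Big)^{1/2}.$$
On the event that $x$ is a density point of $E$, this is $o(|\log r|)$ in probability as $r\to0$. On that event the average is thus $o(|\log r|^{1/2})$ in probability. But it is a Gaussian variable with variance of order $|\log r|$, so the event is null. By Fubini's theorem, $|E|=0$ a.s.

In particular a.e.\ point lies in some region, and hence in an outermost one. This gives (3).
\end{proof}

By (3), $u^n$ converges in $L^1(D)$ to $u=\sum_{i\text{ outermost}}\eps_i\ind_{O_i}$, and $u=\pm1$ a.e. Also $|O_i|\to0$ as $i\to\infty$, so the families of regions converge in the sense of Theorem \ref{Thm:main}.

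\subsection{Exploration}\label{Sec:explo}

Call {\em mass} a bounded measurable function $k\geq0$ with compact support in $D$. Fix an orthonormal basis $(e_j)$ of $L^2(D)$ and set
$$V_N(h)=\big(h(\sqrt ke_j)\big)_{j\leq N}\in\R^N,\qquad W_k=\lim_{N\to\infty}\Big(|V_N(\phi+1)|^2-\E|V_N(\phi+1)|^2\Big).$$
The limit exists in $L^2$ since $\sqrt kg\sqrt k$ is Hilbert--Schmidt. It is the centered Wick square of $\phi+1$, tested against $k$.

\begin{Lem}\label{Lem:explo}
Any limit as in Lemma \ref{Lem:compact} can be equipped with a $\sigma$-algebra $\G$, which determines the family of signed outermost regions, such that:
\begin{enumerate}
\item[(a)] given $\G$, the fields $h_1-u$ and $h_2$ are independent and identically distributed;
\item[(b)] $\E\big((\phi+1)(f)\,\big|\,\G,\sigma,W_k\big)\geq0$ for all masses $k$ and $f$, and the same holds with $h_1,h_2$ exchanged;
\item[(c)] the conditional covariance kernel $\hat C$ of $h_2$ given $\G$ satisfies
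$$2\hat C(x,y)=\E\Big(\sum_{i\text{ inner}}\ind_{O_i}(x)\ind_{O_i}(y)\,\Big|\,\G\Big).$$
\end{enumerate}
\end{Lem}
\begin{proof}
Regard fields as points of $\R^{\mc F}$, where ${\mc F}$ is a countable dense rational subspace of $C_c^\infty(D)$. Let $\mu^n$ be the conditional law of $h_2^n$ given $\G^n$. These random measures are tight since their means are, so we may assume that they converge, jointly with the rest, to some $\mu$. Let $\G$ be generated by $\mu$ and by the sequence of the functions $\eps_i\ind_{O_i}$ with $i$ outermost, renumbered consecutively. The discrete counterparts of these variables are $\G^n$-measurable.

Given these variables, $(h_1^n-u^n,h_2^n)$ has law $\mu^n\otimes\mu^n$. Testing against bounded continuous functions gives (a). The joint law of $\mu$, the regions, the relation $\succ$ and the signs is invariant under the operation that reverses $\eps_i$ if $i$ is inner. This gives (c).

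For (b), note first that by (H2) the convergence of the fields extends to compactly supported test functions in $L^2$. Consider
$$X^n=\int k(h_1^n+1)h_2^n=\frac14\int k\big((\sigma^n+1)^2-(\phi^n+1)^2\big),\qquad X_N^n=V_N(h_1^n+1)\cdot V_N(h_2^n).$$
Let $T$ be the projection on the span of $(e_j)_{j>N}$. Then
$$\E(X^n-X_N^n)^2\leq\|T\sqrt kC_n\sqrt kT\|^2+\|T\sqrt kC_n\sqrt kT\|\int k,$$
which tends to $0$ as $n\to\infty$ and then $N\to\infty$. So $X^n$ converges, jointly with everything else, to $X=\lim_NV_N(h_1+1)\cdot V_N(h_2)$. By Lemma \ref{Lem:discr} (3), $\E((\phi^n+1)(f)F)\geq0$ whenever $F$ is a nonnegative bounded continuous function of $\sigma^n$, $X^n$ and the variables above. Since $\phi^n(f)$ is bounded in $L^2$, we get $\E((\phi+1)(f)|\G,\sigma,X)\geq0$. Finally $W_k$ is a function of $(\sigma,X)$, because
$$|V_N(\phi+1)|^2=|V_N(\sigma+1)|^2-4V_N(h_1+1)\cdot V_N(h_2).$$
The argument is symmetric in the two configurations.
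\end{proof}

\section{$\CLE_4$ via screening}

In this section we fix a limit as in Lemmas \ref{Lem:compact} and \ref{Lem:explo}. Let $U$ be the union of the open disks in $D$ which are contained, up to a null set, in a single outermost region, and let $A=D\setminus U$. The set $U$ is $\G$-measurable and does not depend on the signs. At this stage it could be empty. We will show that $(A,u)$ has the properties of Theorem \ref{Thm:ASW}.

\subsection{The screening estimate}

For a mass $k$, let
$$v_k(x)=\E_x\exp\Big(-\frac1{2\pi}\int_0^\tau k(B_t)dt\Big),$$
where $B$ is a Brownian motion and $\tau$ its exit time from $D$. Set $\|f\|_*=\int|f|+(|f|,g|f|)^{1/2}$. The next lemma uses only that $h_1,h_2$ are independent free fields, together with properties (a) and (b).

\begin{Lem}\label{Lem:screen}
There is a universal constant $C$ such that, if $k$ is a mass, $\psi\in C_c^\infty(D)$ and $k\psi=0$, then for $i=1,2$,
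$$\E\Big(e^{-\frac14\int k(u+1)^2}\,\big|\E(h_i(L\psi)|\G)\big|\Big)\leq C\|L\psi\|_*\Big(\sup_{\supp\psi}v_k\Big)^{1/6}.$$
The same holds with $u-1$ in place of $u+1$.
\end{Lem}
\begin{proof}
The second statement follows from the first by exchanging $h_1$ and $h_2$. We first force the two fields to agree on the support of $k$, then show that $\G$ says little about either of them under this constraint, and finally remove the constraint.

{\bf First step.} Put $\tilde h_1=h_1+1$ and $\tilde h_2=h_2$. Let $Y_i=V_N(\tilde h_i)+\xi_i$, where $\xi_1,\xi_2$ are standard Gaussian vectors, independent of each other and of everything else, with density ${\sf n}$. The density of $Y_i$ and its conditional density given $\G$ are
$$p_i(y)=\E\,{\sf n}(y-V_N(\tilde h_i)),\qquad q_i(y)=\E\big({\sf n}(y-V_N(\tilde h_i))\,\big|\,\G\big).$$
For $y\in\R^N$, let $\P^y$ be the measure conditioned on $Y_1=Y_2=y$:
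$$\frac{d\P^y}{d\P}=\prod_{i=1,2}\frac{{\sf n}(y-V_N(\tilde h_i))}{p_i(y)}.$$
This density is a product, so under $\P^y$ the fields $h_1,h_2$ are still independent, and still conditionally independent given $\G$. Its restriction to $\G$ is $q_1(y)q_2(y)/(p_1(y)p_2(y))$.

By the parallelogram identity, the density can also be written as $R_Nw_y(\sigma)$, where $R_N$ is proportional to $\exp(-\frac14|V_N(\phi+1)|^2)$. Since $\phi$ and $\sigma$ are independent, both factors can be taken to have mean $1$. By Lemma \ref{Lem:mass}, $R_N$ converges in $L^2$ to a function $R$ of $W_k$.

{\bf Second step.} Let $f$ be a mass and $M=\E^y((\phi+1)(f)|\G)$. By (b),
$$\E\big(Rw_y(\sigma)(\phi+1)(f)\ind_{M<0}\big)\geq0.$$
Using again the independence of $\phi$ and $\sigma$, the negative part of $M$ satisfies
$$\E^yM^-\leq\E\big(|R_N-R|\,|(\phi+1)(f)|\big)=o(1).$$
Here and below, $o(1)$ refers to $N\to\infty$ and is uniform in $y$. By Lemma \ref{Lem:mass}, $\E^yM=(v_k,f)+o(1)$ and $\E^yM^4\leq C\|f\|_*^4+o(1)$. Therefore
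$$\E^yM^2\leq(\E^y|M|)^{2/3}(\E^yM^4)^{1/3}\leq C(v_k,f)^{2/3}\|f\|_*^{4/3}+o(1).$$
Now set
$$I_i=I_i(f,y)=\E^y(h_i(f)|\G)-\E^y(h_i(f)).$$
Conditional independence shows that $\E^y(I_1I_2)$ is the covariance of $h_1(f)$ and $h_2(f)$ under $\P^y$. This covariance is zero. As $I_1-I_2=M-\E^yM$, we obtain
$$\E^yI_1^2+\E^yI_2^2\leq\E^yM^2.$$
Take $f=L\psi$ from now on, and write $\bar v=\sup_{\supp\psi}v_k$. Applying the above to the positive and negative parts of $f$ gives
\begin{equation}\label{eq:pair}
\sup_y\E^yI_i^2\leq C\bar v^{2/3}\|f\|_*^2+o(1).
\end{equation}

{\bf Conclusion.} Since $k\psi=0$, the variable $h_i(f)$ is independent of $Y_i$. Hence $\E^y(h_i(f))=0$ and $I_i=\E(h_i(f)|\G,Y_i=y)$. It follows that
$$\E(h_i(f)|\G)=\int q_iI_i\,dy,\qquad\E\int q_iI_i^2\,dy\leq\|f\|_*^2.$$
Let $t=\int k(u+1)^2$. By (a), $q_1$ is the translate of the Gaussian mixture $q_2$ by the vector $V_N(u+1)$, whose squared norm is at most $t$. The function $(a,b)\mapsto a^2/b$ is convex, and $\int{\sf n}(y-a)^2/{\sf n}(y-b)\,dy=e^{|a-b|^2}$. Thus $\int q_i^2/q_{3-i}\leq e^t$. By H\"older's inequality, and then the Cauchy--Schwarz inequality with $\int p_2=1$,
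\begin{align*}
\int q_i|I_i|&\leq\Big(\int\sqrt{q_1q_2}\,|I_i|\Big)^{1/2}\Big(\int q_iI_i^2\Big)^{1/4}\Big(\int\frac{q_i^2}{q_{3-i}}\Big)^{1/4}\\
&\leq e^{t/4}\Big(\int\frac{q_1q_2}{p_2}I_i^2\Big)^{1/4}\Big(\int q_iI_i^2\Big)^{1/4}.
\end{align*}
The first integral in the last line has expectation $\int p_1(y)\E^y(I_i^2)dy$, which is controlled by \eqref{eq:pair}. Multiply by $e^{-t/4}$, take expectations, and let $N\to\infty$.
\end{proof}

\subsection{Markov property}

\begin{Lem}\label{Lem:markov}
Almost surely, the following hold.
\begin{enumerate}
\item For all $\psi\in C_c^\infty(U)$, $f\in C_c^\infty(D)$ and $i=1,2$,
\begin{equation}\label{eq:laplace}
\E\big(e^{h_i(f+L\psi)}\,\big|\,\G\big)=e^{(f,\psi)+\frac12(\psi,L\psi)}\,\E\big(e^{h_i(f)}\,\big|\,\G\big).
\end{equation}
\item Every open disk in $D$ on which $u$ is a.e.\ constant is contained in $U$.
\item Every component $\Omega$ of $U$ is simply connected. On $\Omega\times\Omega$ we have $\hat C=g_\Omega+w$, where $w\geq0$ is harmonic in each variable.
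\end{enumerate}
\end{Lem}
\begin{proof}
Let $\gamma\subset D$ be a simple closed polygon with rational vertices, $V$ its interior, and $\psi\in C_c^\infty(V)$. Let $S\subset D$ be a compact neighborhood of $\gamma$ disjoint from $\supp\psi$, and take $k=M\ind_S$. A Brownian motion started in $V$ spends positive time in $S$ before leaving $D$. So by Dini's theorem $v_k\to0$ uniformly on $\supp\psi$ as $M\to\infty$. Lemma \ref{Lem:screen} shows that $\E(h_i(L\psi)|\G)=0$ on the event that $u$ is a.e.\ constant on $S$.

Now reweight $\P$ by $e^{\sigma(f)}$. Under the new measure, $h_1-gf$ and $h_2-gf$ are independent free fields. They satisfy (a), since the conditional laws of $h_1-u$ and $h_2$ are reweighted in the same way. They satisfy (b), since the weight is a function of $\sigma$. The previous paragraph applies to them and gives, on the same event,
\begin{equation}\label{eq:stein}
\E\big(h_i(L\psi)e^{h_i(f)}\,\big|\,\G\big)=(f,\psi)\,\E\big(e^{h_i(f)}\,\big|\,\G\big).
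\end{equation}
The norm of $h_i$ in $H^{-1}(D)$ has all exponential moments, so both sides are a.s.\ continuous in $f$ and $\psi$. Therefore, almost surely, \eqref{eq:stein} holds for every $\gamma$ near which $u$ is constant, every $\psi\in C_c^\infty(V)$ and every $f$. A partition of unity extends it to all $\psi\in C_c^\infty(U)$. Replacing $f$ by $f+sL\psi$ and integrating in $s$ gives (1).

Let $\gamma$ be a polygon near which $u$ is constant. Differentiating \eqref{eq:stein} at $f=0$ gives $(f,\hat CL\psi)=(f,\psi)$. So $w=\hat C-g_V$ is harmonic in each variable on $V\times V$, in the sense of distributions and hence classically. By (c), $\hat C\geq0$, so that $w\geq0$ by the minimum principle. In particular $\hat C>0$ a.e.\ on $V\times V$. But (c) also shows that $\hat C$ vanishes on $O\times(D\setminus O)$ for each outermost region $O$. Hence $V$ lies in a single outermost region, and $V\subset U$.

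This proves (2). It also shows that a component $\Omega$ of $U$ contains the interior of every rational polygon drawn in it, so $\Omega$ is simply connected. The decomposition of $\hat C$ on $\Omega\times\Omega$ is obtained as on $V\times V$.
\end{proof}

The complement of $U$ in the sphere is connected by (3). It follows that $A\cup\partial D$ is connected.

\subsection{Size of the explored set}

We now use Lemma \ref{Lem:screen} quantitatively. For the mass
\begin{equation}\label{eq:annmass}
k(z)=\frac{\pi\alpha^2}{|z-x|^2}\ind_{a<|z-x|<b},
\end{equation}
Lemma \ref{Lem:mass} gives $v_k\leq2(a/b)^\alpha$ on $B(x,a)$. The gain is linear in $\alpha$, while the cost $\int k=2\pi^2\alpha^2\log(b/a)$ is quadratic.

\begin{Lem}\label{Lem:size}
There is a universal $c_0\in(0,1)$ such that, for every compact $K\subset D$:
\begin{enumerate}
\item $\E|\{x\in K:\dist(x,A)\leq r\}|=O(r^{c_0})$. In particular $A$ has zero area.
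\item For each $\eta\in(0,1)$, a.s., for all small enough dyadic $r$ and all $a\in A\cap K$, both $\{u=1\}$ and $\{u=-1\}$ have area at least $r^{2+\eta}$ in $B(a,2r)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $K'\subset D$ be a compact neighborhood of $K$. By (a), $u(L\psi)=\E(h_1(L\psi)-h_2(L\psi)|\G)$, so Lemma \ref{Lem:screen} bounds $u(L\psi)$.

{\bf First step.} Let $x\in K'$ and choose $\psi$ supported in $B(x,r)$ with $L\psi=(\theta_r-\theta_{r/2})(\cdot-x)$. Use \eqref{eq:annmass} with $a=r$ and a fixed $b<\dist(K',\partial D)$. Since $(u+1)^2\leq4$,
$$\E|u*\theta_r(x)-u*\theta_{r/2}(x)|=O\big(|\log r|^{1/2}r^{\alpha/6-2\pi^2\alpha^2}\big).$$
For small $\alpha$ the exponent is positive. Summing over dyadic scales, we find a universal $c_1\in(0,1)$ such that, on any compact subset $K'$ of $D$,
\begin{equation}\label{eq:holder}
\E\int_{K'}|u-u*\theta_r|=O(r^{c_1}).
\end{equation}

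{\bf Second step.} Let $m_\pm(x,r)=|\{u=\pm1\}\cap B(x,r)|$. We claim that, uniformly in $x\in K'$,
\begin{equation}\label{eq:improve}
\P\big(m_\pm(x,r)\leq r^{2+\eta},\ m_\pm(x,r/2)>r^4\big)=O(r^3).
\end{equation}
By symmetry we treat $m_+$. Let $E=\{m_+(x,r)\leq r^{2+\eta}\}$. Use \eqref{eq:annmass} with $a=3r/4$, $b=r$ and $\alpha=r^{-\eta/2}$. On $E$, $\int k(u+1)^2$ is bounded by a constant. Let $s=r^{7/c_1}$. For $z\in B(x,r/2)$, Lemma \ref{Lem:screen} with $L\psi=(\theta_s-\theta_{r/4})(\cdot-z)$ gives
$$\E\big(\ind_E|u*\theta_s(z)-u*\theta_{r/4}(z)|\big)=O\big(|\log r|^{1/2}(3/4)^{\alpha/6}\big)=O(r^7).$$
On $E$ we also have $u*\theta_{r/4}(z)\leq-1+O(r^\eta)\leq0$ for small $r$. Using \eqref{eq:holder} at scale $s$,
$$\E\big(\ind_Em_+(x,r/2)\big)\leq\E\Big(\ind_E\int_{B(x,r/2)}|u-u*\theta_{r/4}|\Big)=O(r^7).$$
Markov's inequality gives \eqref{eq:improve}.

{\bf Conclusion.} For dyadic $r$, let $\Lambda_r=K'\cap\frac r{100}\Z^2$. Let ${\mc E}_r$ be the event that none of the events in \eqref{eq:improve} occurs at a dyadic scale $r'\leq r$ with center in $\Lambda_{r'}$. Then $\P({\mc E}_r^c)=O(r)$, and a.s.\ ${\mc E}_r$ holds for all small $r$.

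Assume ${\mc E}_r$ with $r$ small. Let $x\in\Lambda_r$ be within $2r$ of $K$, and suppose $m_+(x,r)\leq r^{2+\eta}$. Given $y\in B(x,r/4)$, set $r_j=8^{-j}r$ and $x_0=x$, and for $j\geq1$ let $x_j$ be a point of $\Lambda_{r_j}$ nearest to $y$. Then $B(x_{j+1},r_{j+1})\subset B(x_j,r_j/2)$. By induction,
$$m_+(x_{j+1},r_{j+1})\leq r_j^4\leq r_{j+1}^{2+\eta}.$$
So $y$ is not a density point of $\{u=1\}$. Thus $u=-1$ a.e.\ on $B(x,r/4)$, and this disk lies in $U$ by Lemma \ref{Lem:markov}. The same holds for $m_-$.

Consequently, on ${\mc E}_r$, if $a\in A$ is within $r$ of $K$, the nearest point $x\in\Lambda_r$ satisfies $m_\pm(x,r)>r^{2+\eta}$. This gives (2). If $z\in K$ and $\dist(z,A)\leq r$, it also gives $m_\pm(z,3r)>r^{2+\eta}$, hence $|u(z)-u*\theta_{8r}(z)|\geq cr^\eta$. Taking $\eta=c_0=c_1/2$ and using \eqref{eq:holder} proves (1).
\end{proof}

\subsection{Separation of nested loops}

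The term $w$ in Lemma \ref{Lem:markov} is the covariance of a possible random boundary condition on $A$. It could only be produced by inner loops running along an outermost one. We show that such contacts have dimension less than one.

\begin{Lem}\label{Lem:sep}
There is $\beta\in(0,1)$ such that a.s., for every inner region $O_j$ and every compact $K\subset D$,
$$\int_{O_j\cap K}\dist(z,A)^{-1-\beta}dz<\infty.$$
\end{Lem}
\begin{proof}
The radial function $\Theta=4\theta_1-5\theta_2+\theta_4$ satisfies $\int\Theta=\int|z|^2\Theta=0$. Two applications of Newton's theorem give $\Theta=\Delta^2\rho$, with $\rho$ smooth, radial and supported in $B(0,4)$. Fix $\chi\in C_c^\infty(D)$, nonnegative and equal to $1$ near $K$.

For small dyadic $r$, write $\chi=\sum_B\chi_B$, where $\chi_B$ is supported in a disk of radius $r$ centered on $r\Z^2$, and its derivatives of order $s$ are $O(r^{-s})$. The index $B$ stands for the concentric closed disk of radius $4r$. Define symmetric kernels and centered quadratic forms by
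$$T_B(x,y)=r^2\Delta_x\Delta_y\Big(\chi_B\big(\tfrac{x+y}2\big)\rho\big(\tfrac{x-y}r\big)\Big),\qquad Z_B=(\phi\otimes\phi)(T_B)-\E(\phi\otimes\phi)(T_B).$$
The variable $Z_B$ depends only on $\Delta\phi$ in the interior of $B$. By scaling, $\E Z_B^4=O(r^8)$. Consider
$$S=\sum_BZ_B\ind_{B\not\subset U}.$$

Let $B,B'$ be disjoint. Then $Z_B$ and $Z_{B'}$ are independent. Moreover \eqref{eq:laplace} and (a) show that, given $\G$ and on the event $\{B\subset U\}$, the variable $Z_B$ has its unconditional law and is independent of $Z_{B'}$. Thus $\E(Z_BZ_{B'}|\G)=0$ as soon as one of the two disks lies in $U$, and
$$\E\big(Z_BZ_{B'}\ind_{B\not\subset U}\ind_{B'\not\subset U}\big)=\E(Z_BZ_{B'})=0.$$
There are $O(r^{-2})$ disks, each meeting a bounded number of others. By Lemma \ref{Lem:size}, $\sum_B\P(B\not\subset U)=O(r^{c_0-2})$. Hence
\begin{equation}\label{eq:S}
\E S^2\leq Cr^4\sum_B\P(B\not\subset U)^{1/2}=O(r^{2+c_0/2}).
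\end{equation}

Now condition on the unsigned regions and on $\succ$. This determines $U$. For $i\neq j$, the conditional expectation of $\eps_i\eps_jS$ is
$$2\sum_{B\not\subset U}\iint_{O_j\times O_i}T_B.$$
By \eqref{eq:S} and the Borel--Cantelli lemma, this is a.s.\ $O(r^{1+c})$ along dyadic $r$, with $c=c_0/8$.

Let $O_j$ be inner and let $O_i$ be the outermost region containing it. If $B\subset U$, then $\ind_{O_i}$ is constant on $B$. Since $\int T_B(x,y)dy=0$, the corresponding integral vanishes, and we may sum over all $B$. For the same reason we may replace $O_i$ by $D\setminus O_i$, at the cost of a sign. In the variables $z=x-y$ and $z'=(x+y)/2$,
$$\Delta_x\Delta_y=(\Delta_z+\tfrac14\Delta_{z'})^2-(\nabla_z\cdot\nabla_{z'})^2,$$
so that
$$\sum_BT_B(x,y)=\chi(z')(4\theta_r-5\theta_{2r}+\theta_{4r})(z)+O(\ind_{|z|\leq4r}).$$
The error term integrates to $O(r^2)$. Setting
$$J(r)=\iint_{O_j\times(D\setminus O_i)}\chi\big(\tfrac{x+y}2\big)\theta_r(x-y)\,dxdy,$$
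we have proved that $4J(r)-5J(2r)+J(4r)=O(r^{1+c})$.

The increments $b(r)=J(2r)-J(r)$ thus satisfy $b(r)=\frac14b(2r)+O(r^{1+c})$. Since $c<1$, this gives $b(r)=O(r^{1+c})$. Also $J(r)\to0$ as $r\to0$, because $O_j\subset O_i$. Therefore $J(r)=O(r^{1+c})$.

Finally, $u$ is constant on $O_i$. If $z\in K$ is within $r$ of $A$ and $r$ is small, Lemma \ref{Lem:size} (2), applied to a neighborhood of $K$, gives $|B(z,3r)\setminus O_i|\geq r^{2+c/2}$. Hence
$$|\{z\in O_j\cap K:\dist(z,A)\leq r\}|\leq Cr^{-c/2}J(8r)=O(r^{1+c/2}).$$
The lemma follows with $\beta=c/4$.
\end{proof}

\subsection{Identification}

\begin{Lem}\label{Lem:dirichlet}
Given $\G$, the fields $h_i-\E(h_i|\G)$, $i=1,2$, are independent free fields with covariance $g_U$.
\end{Lem}
\begin{proof}
Let $x\in D$ have rational coordinates, and work on the event $\{x\in U\}$. Let $\Omega$ be the component of $U$ containing $x$, and write $\hat C=g_\Omega+w$ on $\Omega\times\Omega$. We first show that $w=0$.

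Let $F:\U\to\Omega$ be conformal with $F(0)=x$. For $s\geq1$, let $\omega_s$ be the image under $F$ of the normalized area measure on the annulus $\{1-2^{-s}<|z|<1-2^{-s-1}\}$. By the mean value property,
$$\iint\hat C\,d\omega_sd\omega_{s'}=w(x,x)+O(2^{-\max(s,s')}).$$
With (c), this gives
$$\E\Big(\sum_{j\text{ inner}}\big(\omega_{s+1}(O_j)-\omega_s(O_j)\big)^2\,\Big|\,\G\Big)=O(2^{-s}).$$
So the limits $d_j=\lim_s\omega_s(O_j)$ exist a.s.\ for inner $j$, and $\E(\sum_jd_j^2|\G)=2w(x,x)$.

We check that the measures $\omega_s$ do not escape to $\partial D$. Let $F_D$ and $\omega_l^D$ be the analogous (deterministic) objects for $(D,x)$, and let $K_l=F_D(\{|z|\leq1-2^{-l-1}\})$. The measure $\omega_s$ is the law of a Brownian motion from $x$ at a random time before it exits $\Omega$. If this Brownian motion leaves $K_l$ before leaving $\Omega$, it is in $\Omega$ when it first hits each level curve $F_D(\{|z|=r\})\subset K_l$. Hence, if $O$ is the outermost region containing $\Omega$,
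$$\sup_s\omega_s(D\setminus K_l)\leq\omega_l^D(\Omega)\leq\omega_l^D(O).$$
The right-hand side tends to $0$ a.s.\ as $l\to\infty$, since
$$\E\sum_i\omega_l^D(O_i)^2=2\iint g\,d\omega_l^Dd\omega_l^D=O(2^{-l}).$$

Suppose that $d_j>0$ for some inner $j$. For large $l$, the set $Z=O_j\cap\Omega\cap K_l$ then satisfies $\liminf_s\omega_s(Z)>0$. By Lemma \ref{Lem:makarov}, $\int_Z\dist(z,\partial\Omega)^{-1-\beta}dz=\infty$. Since $\partial\Omega\subset A\cup\partial D$, this contradicts Lemma \ref{Lem:sep}. So all $d_j$ vanish and $w(x,x)=0$. Being nonnegative and harmonic in each variable, $w$ vanishes identically.

Thus $\hat C=g_\Omega$ on $\Omega\times\Omega$ for every component $\Omega$ of $U$. Let $f\in C_c^\infty(U)$; its support meets finitely many components. Approximate $g_Uf$ in Dirichlet norm by functions $\psi\in C_c^\infty(U)$ supported in these components. Given $\G$, the variance of $h_i(f-L\psi)$ then tends to $0$. By \eqref{eq:laplace}, $h_i(L\psi)$ is a centered Gaussian with variance $(\psi,L\psi)\to(f,g_Uf)$. So $h_i(f)$ is conditionally Gaussian with variance $(f,g_Uf)$. This extends to all $f\in C_c^\infty(D)$ by dominated convergence, because $A$ has zero area and $\hat C$ is locally integrable. Independence is part of (a).
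\end{proof}

\begin{Thm}\label{Thm:nested}
In any limit as in Lemma \ref{Lem:compact}, the signed regions $(O_i,\eps_i)$ are, generation by generation, the labelled interiors of the nested $\CLE_4$ of level loops of $\phi$.
\end{Thm}
\begin{proof}
We have $\E(\phi|\G)=u$. By Lemma \ref{Lem:dirichlet}, given $\G$, and hence given $(A,u)$, the field $\phi-u$ is a free field with covariance $2g_U$. With Lemmas \ref{Lem:markov} and \ref{Lem:size}, this shows that $(A,u)$ is the pair of Theorem \ref{Thm:ASW}.

Each outermost region is a union of components of $U$. For a.e.\ $x,y$, we compute $\E(u(x)u(y))$ in two ways. By Lemma \ref{Lem:compact}, it is the probability that $x,y$ are in the same outermost region. By Theorem \ref{Thm:ASW}, it is the probability that they are in the same component of $U$. The second event is contained in the first, so they agree a.s. Each outermost region is therefore a single component. This settles the first generation.

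Assume that the statement holds for the first $q$ generations, for all domains and all sequences satisfying (H1) and (H2). By Skorokhod's theorem, realize the data generating $\G^n$ on one probability space, so that $\mu^n$ and the signed outermost regions converge a.s. By Lemma \ref{Lem:condcov}, along a further subsequence, $\hat C_n\to\hat C=g_U$ in $L^2(\nu\otimes\nu)$ a.s.

Fix such a realization. Consider outermost loops $\ell^n$ whose regions $O^n$ converge to a component $\Omega$ of $U$. Let $\Gamma_n'$ be the subgraph induced by the vertices strictly inside $\ell^n$. For $x\in\Omega$, let $\iota_n'(x)$ be the face of $\Gamma_n'$ containing $\iota_n(x)$. By Lemma \ref{Lem:discr} (2), given $\G^n$, the configurations on $\Gamma_n'$ are two independent dimer samples. Their centered height functions are
$$\ind_{O^n}\big(h_i^n-\E(h_i^n|\G^n)\big).$$
Their covariance $\ind_{O^n\times O^n}\hat C_n$ converges to $g_\Omega$ in $L^2_{\rm loc}(\Omega\times\Omega)$, which is (H2) in $\Omega$. For $f\in C_c^\infty(\Omega)$, the conditional variance of $h_2^n(f\ind_{D\setminus O^n})$ tends to $0$. So (H1) in $\Omega$ follows from $\mu^n\to\mu$ and Lemma \ref{Lem:dirichlet}.

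The induction hypothesis applies to $(\Omega,\Gamma_n',\iota_n')$. Conditionally on the exploration, the field $\phi^n-u^n$ in $\Omega$ and the first $q$ generations of signed regions inside $\ell^n$ converge jointly to a free field in $\Omega$ and its first $q$ generations of level loops. Integrating over the exploration, the limiting regions of generations $2,\dots,q+1$ inside $\Omega$ are those of the level loops of $(\phi-u)|_\Omega$. This is the statement for $q+1$ generations.
\end{proof}

\section{Technical results}

Three lemmas remain to be proved. They concern the massive free field, the size of sets charged by harmonic measure, and the convergence of conditional covariances.

\subsection{Massive fields}

\begin{Lem}\label{Lem:mass}
Let $\phi$ be a free field with covariance $2g$, let $k$ be a mass, and let $R_N$ be the multiple of $\exp(-\frac14|V_N(\phi+1)|^2)$ with mean $1$. Then $R_N$ converges in $L^2$ to a multiple of $e^{-W_k/4}$. Under $R_Nd\P$, the field $\phi+1$ is Gaussian, its covariance operator is at most $2g$, and its mean converges to $v_k$ in $L^2(D)$.

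If $k$ is given by \eqref{eq:annmass} and $\overline{B(x,b)}\subset D$, then $v_k\leq2(a/b)^\alpha$ on $B(x,a)$.
\end{Lem}
\begin{proof}
The vector $V=V_N(\phi+1)$ is Gaussian, with $|\E V|^2\leq\int k$ and covariance $\Sigma$ satisfying $\|\Sigma\|\leq2\|\sqrt kg\sqrt k\|$. For $t>0$, Gaussian integration gives
$$1\leq\E e^{-t(|V|^2-\E|V|^2)}\leq e^{t|\E V|^2}\frac{e^{t\Tr\Sigma}}{\det(1+2t\Sigma)^{1/2}}\leq e^{t\int k+t^2\|\Sigma\|^2}.$$
These bounds are uniform in $N$, which gives the convergence in $L^2$. The reweighting preserves Gaussianity and decreases the covariance. If $P$ is the projection on the span of $e_1,\dots,e_N$, the new mean is
$$1-g\sqrt kP(1+P\sqrt kg\sqrt kP)^{-1}P\sqrt k.$$
It converges to the solution of $v=1-g(kv)$, which is $v_k$ by the Feynman--Kac formula.

For \eqref{eq:annmass}, consider the function
$$z\mapsto\frac{\cosh(\alpha\log^+(|z-x|/a))}{\cosh(\alpha\log(b/a))}.$$
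Like $v_k$, it solves $(L+k)v=0$ in $B(x,b)$. On the boundary of this disk it equals $1\geq v_k$. The maximum principle gives the bound.
\end{proof}

\subsection{Harmonic measure}

The following is a weak form of Makarov's lower bound on the dimension of harmonic measure \cite{Mak}. The measures $\omega_s$ are those of the proof of Lemma \ref{Lem:dirichlet}.

\begin{Lem}\label{Lem:makarov}
Let $F:\U\to\Omega$ be conformal, and let $Z\subset\Omega$ be measurable with $\liminf_s\omega_s(Z)>0$. Then $\int_Z\dist(z,\partial\Omega)^{-1-\beta}dz=\infty$ for all $\beta\in(0,1)$.
\end{Lem}
\begin{proof}
We use the distortion estimates (Chapter 1 of \cite{Pom})
$$\Big|\frac{F''(z)}{F'(z)}\Big|\leq\frac6{1-|z|^2},\qquad\dist(F(z),\partial\Omega)\leq(1-|z|^2)|F'(z)|.$$
By Green's formula, the mean of $|\log(F'/F'(0))|^2$ on the circle of radius $r$ is
$$\frac2\pi\int_{|z|<r}\Big|\frac{F''(z)}{F'(z)}\Big|^2\log\frac r{|z|}\,dz=O\Big(1+\log\frac1{1-r}\Big).$$
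By Chebyshev's inequality, there are $c,C>0$ such that, for large $s$, the $s$-th annulus contains a set of area at least $c2^{-s}$ on which $F\in Z$ and $|F'|\geq e^{-C\sqrt s}$. Changing variables, the integral in the statement is at least the integral of $(1-|z|^2)^{-1-\beta}|F'(z)|^{1-\beta}$ over this set. This is at least $c'2^{\beta s}e^{-C\sqrt s}$, which is unbounded in $s$.
\end{proof}

\subsection{Conditional covariances}

\begin{Lem}\label{Lem:condcov}
In the setting of Lemma \ref{Lem:explo}, suppose that $\mu^n\to\mu$ almost surely. Then $\hat C_n\to\hat C$ in $L^2(\nu\otimes\nu)$, in probability.
\end{Lem}
\begin{proof}
Let $f\in{\mc F}$. The second moment of $h(f)$ under $\mu$ is at most the lower limit of its second moments under $\mu^n$, and the expectations converge by (H2). By Scheff\'e's argument, these second moments converge in $L^1$. The first moments then converge in probability, and so $(f,\hat C_nf)\to(f,\hat Cf)$ in probability. Moreover $\E\|\hat C_n\|^2$ is bounded, by \eqref{eq:walsh}. Hence $\Pi\hat C_n\Pi\to\Pi\hat C\Pi$ in probability, for each $\Pi$.

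For a positive operator $Q$ and projections $\Pi\leq\Pi'$, writing $\Pi Q(1-\Pi')=(\Pi Q^{1/2})(Q^{1/2}(1-\Pi'))$ gives
$$\|Q(1-\Pi')\|^2\leq\|(1-\Pi)Q(1-\Pi)\|^2+\Tr(\Pi Q\Pi)\,\|(1-\Pi')Q(1-\Pi')\|.$$
Apply this to $Q=\hat C_n$ and use \eqref{eq:walsh}. The first term has expectation at most $\delta_\Pi^2+o(1)$. For fixed $\Pi$ the trace is tight, and the last factor has second moment at most $\delta_{\Pi'}^2+o(1)$. Choosing first $\Pi$ and then $\Pi'$ makes $\|\hat C_n-\Pi'\hat C_n\Pi'\|$ small in probability, uniformly for large $n$. The lemma follows.
\end{proof}

\end{document}
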